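\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\title{Periodic Kerr black holes for the $3+1$ vacuum Einstein equations:
existence, uniqueness and the exact threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\maketitle

\begin{abstract}
We construct and classify the stationary axisymmetric vacuum space-times made of an
infinite periodic row of identical, non-degenerate, rotating black holes. These
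rotating analogues of the Myers--Korotkin--Nicolai solutions were so far known only
numerically. Let $A$ and $J\neq0$ be the area and the angular momentum of a horizon,
and let $h$ be the fraction of the period that it occupies in Weyl coordinates. We
prove that a solution exists if and only if
$$h<\frac12\quad\text{and}\quad
\frac{8\pi|J|}{A}\leq\frac{\Gamma(1-h)\,\Gamma(\frac12+h)}{\Gamma(1+h)\,\Gamma(\frac12-h)},$$
and that it is then unique. No smallness and no asymptotic expansion are assumed. The
difficulty comes from the logarithmic growth of the Green function of
$\R^2\times\mathbb S^1$, which prevents one from prescribing the asymptotic behaviour
freely.
\end{abstract}

\section{Introduction}

Infinitely many Schwarzschild black holes, evenly spaced on a line, can stay in
equilibrium. The corresponding static vacuum solutions were found by Myers \cite{My}
and by Korotkin and Nicolai \cite{KN}. After a quotient, they describe one black hole
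in a space with a compact direction. They are asymptotic to Kasner metrics, and they
are the model for one of the three classes in the classification of static black holes
\cite{Re,RP}. It has been an open problem to know whether the Kerr black hole has
similar periodic analogues. In this paper we solve this problem for non-degenerate
horizons.

The static equations are linear in Weyl coordinates, so the static solutions are given
by a renormalized series. With rotation the equations are nonlinear. Peraza, Reiris and
Ortiz \cite{PRO} solved them numerically. They observed that solutions with given area
and angular momentum seem to exist only above a critical separation, and that they
approach the metrics of Lewis and van Stockum \cite{Le,vS}. Peraza and Reiris \cite{PR}
then proved that static solutions whose horizons are too close to each other cannot be
put into rotation. Further numerical studies are \cite{KP}, which uses long chains of
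solitons, and \cite{OP}, which treats several horizons per period. To our knowledge,
existence had not been proved for any $J\neq0$, and neither uniqueness nor a formula
for the critical separation was known.

\subsection{Reduction of the Einstein equations}

We use the Weyl--Papapetrou form of the metric (see for instance \cite{We1}),
\begin{equation}\label{metric}
\mathbf g=-\frac{\rho^2}{X}dt^2+X(d\phi-\Omega\,dt)^2+\frac{e^{2\gamma}}{X}(d\rho^2+dz^2),
\end{equation}
where $\phi\in\R/2\pi\Z$, and $X>0$, $\Omega$, $\gamma$ depend on $\rho>0$ and
$z\in\R$. We regard them as axisymmetric functions on $\R^3$, and write
$\Delta=\partial_\rho^2+\rho^{-1}\partial_\rho+\partial_z^2$. The metric is vacuum if
and only if there is a twist potential $Y$ such that
\begin{gather}
\label{omega}\Omega_\rho=-\rho X^{-2}Y_z,\qquad \Omega_z=\rho X^{-2}Y_\rho,\\
\label{hm}\Delta\ln X=-X^{-2}|\nabla Y|^2,\qquad \Delta Y=2\nabla\ln X\cdot\nabla Y,\\
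\label{gamma}\gamma_\rho=\frac\rho4\left(|\Phi_\rho|^2-|\Phi_z|^2\right),\qquad
\gamma_z=\frac\rho2\,\Phi_\rho\cdot\Phi_z .
\end{gather}
Here $\Phi=(X,Y)$ takes values in the hyperbolic plane $\mathbb H^2$, with metric
$X^{-2}(dX^2+dY^2)$. The system \eqref{hm} says that $\Phi$ is a harmonic map. It
implies that \eqref{omega} and \eqref{gamma} can be integrated, and that
\begin{equation}\label{curv}
\gamma_{\rho\rho}+\gamma_{zz}=-\tfrac14|\nabla\Phi|^2 .
\end{equation}

We will also need a matrix form of the equations. Let $G$ be the Gram matrix of the
Killing fields $\xi=\partial_t$ and $\eta=\partial_\phi$, which we identify with the
canonical basis of $\R^2$. We have $\det G=-\rho^2$. We set
$$\Theta=\tfrac12\rho\,G^{-1}dG=\Pi\,d\rho+V\,dz,\qquad *\Theta=\Pi\,dz-V\,d\rho .$$
Then \eqref{omega} and \eqref{hm} give $d{*\Theta}=0$. Moreover $\tr\Pi=1$, $\tr V=0$
and
\begin{equation}\label{entries}
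\Pi_{12}=-\frac{Y_z}2,\qquad V_{12}=\frac{Y_\rho}2,\qquad
1-4\det\Pi=(\rho\,\partial_\rho\ln X-1)^2-\frac{\rho^2Y_z^2}{X^2}.
\end{equation}

\subsection{Periodic black holes}

Let $L>0$ and $0<h<1$. On the line $\rho=0$, the intervals $|z-nL|\leq hL/2$,
$n\in\Z$, are the \emph{horizon rods}. The intervals between them are the \emph{axis
rods}, and the common endpoints are the \emph{poles}. To a pole $z_0$ we associate
coordinates $r,s\geq0$ by
$$\pm(z-z_0)+i\rho=\tfrac12(r+is)^2 .$$
The sign is chosen so that the adjacent axis rod lies in $\{s=0\}$ and the adjacent
horizon rod in $\{r=0\}$. Note that $\rho=rs$. A function is called \emph{regular} if
it is smooth, and even in $r$ and in $s$, near the pole and the two adjacent open rods.

\begin{df}\label{def}
A \emph{periodic solution} is a smooth vacuum metric \eqref{metric} such that
\begin{itemize}
\item[(i)] $X$, $\Omega$ and $\gamma$ are $L$-periodic in $z$;
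\item[(ii)] for each pole there are regular functions $u,\omega,\beta$, with
$\beta=u$ on $\{s=0\}$ and $\beta$ constant on $\{r=0\}$, such that
\begin{equation}\label{pole}
\mathbf g=-r^2e^{-u}dt^2+s^2e^u(d\phi-r^2\omega\,dt)^2+e^{2\beta-u}(dr^2+ds^2).
\end{equation}
\end{itemize}
It is a \emph{periodic black hole} if in addition
\begin{itemize}
\item[(iii)] no causal curve reaches $\rho=\infty$ in a finite time $t$.
\end{itemize}
\end{df}

Condition (ii) is the usual condition for $\mathbf g$ to extend smoothly to the axis,
with no conical singularity, and across a bifurcate Killing horizon. We have used the
freedom $\phi\mapsto\phi+ct$ to make $\xi$ the generator of the horizons. Condition
(iii) holds whenever the level sets of $t$ are Cauchy surfaces of the exterior. It is
equivalent to the completeness of $\rho^{-2}e^{2\gamma}(d\rho^2+dz^2)$ on
$\{\rho\geq1\}$, and it is our only assumption at infinity.

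The surface gravity $\kappa$, the area $A$ and the Komar angular momentum $J$ of a
horizon are given by
\begin{equation}\label{AJ}
\kappa=e^{-\beta}|_{r=0}=e^{-u}|_{r=s=0},\qquad A=\frac{2\pi hL}{\kappa},\qquad
Y(\rho,z+L)=Y(\rho,z)+8J .
\end{equation}
By \eqref{omega} and \eqref{pole}, near each pole $Y$ is a constant plus $s^4$ times a
regular function. The change of coordinates $(t,\rho,z)\mapsto(Lt,\rho/L,z/L)$
preserves $h$, $A$ and $J$. We therefore take $L=1$ unless $L$ appears explicitly.

For finitely many black holes, Weinstein \cite{We1,We2} solves \eqref{hm} by showing
that a harmonic map exists at a bounded distance from a suitable approximate solution.
This relies on the decay of the Green function of $\R^3$. Here the Green function grows
like $\ln\rho$. Besides, the angular momentum forces $Y_z\approx8J$ at infinity, so
that the source $X^{-2}|\nabla Y|^2$ has a long tail, which is only just integrable for
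the most rapidly rotating solutions.

The same two difficulties occur for the constraint equations on $\R^2$, and we take our
starting point from Huneau's treatment of that problem \cite{Hu}. Her idea is to put in
the ansatz an exact solution which is locally flat but carries the momentum, so that
the slowly decaying terms cancel identically. Those of its parameters which are tied to
the cokernel of the Laplacian are not prescribed, and are found together with the
solution. In our problem this role is played by the Lewis solutions
\begin{equation}\label{lewis}
X=8|J|\,\rho\,\frac{\sinh\big(a\ln(\rho/\rho_0)\big)}{a},\qquad Y=8Jz\qquad(\rho>\rho_0),
\end{equation}
where $a\geq0$, and the quotient means $\ln(\rho/\rho_0)$ if $a=0$. For $a>0$ they are
locally static, but they carry angular momentum. We will prescribe $a$ and let the
equations select $\rho_0$.

\section{Main result}

We first collect the known results that we use. We write
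$\av f(\rho)=\int_0^1f(\rho,z)\,dz$, and $f=O(\rho^{-\infty})$ if $f=O(\rho^{-k})$ as
$\rho\to\infty$ for every $k$.

\subsection{Harmonic maps and complete surfaces}

\begin{prp}\label{facts}
The following holds for maps from Euclidean domains to $\mathbb H^2$.
\begin{enumerate}
\item On a smooth bounded domain, the Dirichlet problem for harmonic maps with smooth
boundary values has a smooth solution \cite{Ha}.
\item If $\Phi$ is harmonic and $\Phi_0$ is smooth, with tension field
$\mathcal T(\Phi_0)$, then $\Delta\dist(\Phi,\Phi_0)\geq-|\mathcal T(\Phi_0)|$ in the
sense of distributions \cite{SY,We2}.
\item If $\Phi$ is harmonic, $|\nabla\Phi|^2$ is subharmonic. If moreover $\Phi$ maps
a ball of radius $\ell$ to a set of diameter at most $K$, then at the centre
$$|\partial^k\ln X|+X^{-1}|\partial^kY|\leq C(k,K)\,\ell^{-k},\qquad k\geq1 .$$
\end{enumerate}
\end{prp}

The last item follows from the Bochner formula, Cheng's gradient estimate \cite{Ch} and
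Schauder estimates. Note that $(X,Y)\mapsto(cX,cY+c')$ is an isometry for $c>0$. We
will often use that a linear subspace of codimension two is removable for bounded
subharmonic functions.

\begin{thm}[Cohn-Vossen, see \cite{SST}]\label{cv}
For a complete metric on $[0,\infty)\times\mathbb S^1$ with Gauss curvature $K\geq0$,
one has $\int K+\int_\partial k_g\leq0$, where $k_g$ is the geodesic curvature of the
boundary, with the sign convention of the Gauss--Bonnet formula.
\end{thm}

\subsection{Main result}

\begin{thm}\label{main}
Let $0<h<1$, $A>0$ and $J\neq0$. A periodic black hole with parameters $(h,A,J)$ exists
if and only if
\begin{equation}\label{threshold}
h<\frac12\quad\text{and}\quad\frac{8\pi|J|}{A}\leq
j_*(h):=\frac{\Gamma(1-h)\,\Gamma(\frac12+h)}{\Gamma(1+h)\,\Gamma(\frac12-h)} .
\end{equation}
It is then unique, it is invariant under $z\mapsto-z$, and the level sets of $t$ are
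metrically complete at infinity. The function $X$ is given by \eqref{lewis} up to
$O(\rho^{-\infty})$, for some $\rho_0>0$, where $a$ is the only solution in $[0,1-2h)$
of
\begin{equation}\label{state}
\left(\frac{8\pi J}{A}\right)^2=\frac{\Gamma(1-h)^2}{\Gamma(1+h)^2}\;
\frac{\Gamma(\frac{1+a}2+h)\,\Gamma(\frac{1-a}2+h)}
{\Gamma(\frac{1+a}2-h)\,\Gamma(\frac{1-a}2-h)} .
\end{equation}
\end{thm}

Since $\Gamma'/\Gamma$ is increasing, $j_*$ decreases strictly from $1$ to $0$ on
$(0,\frac12)$. Writing $2m=hL$ for the length of a horizon rod, we obtain the critical
separation observed in \cite{PRO}.

\begin{cor}
Let $m>0$ and $0<8\pi|J|<A$. A periodic black hole with these parameters and with
period $L$ exists if and only if $L\geq2m/j_*^{-1}(8\pi|J|/A)$. The rods of a
Myers--Korotkin--Nicolai solution carry a rotating periodic black hole if and only if
$L>4m$.
\end{cor}

\paragraph{Comments on Theorem \ref{main}}
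\begin{enumerate}
\item The theorem contains an obstruction for close horizons, as in \cite{PR}, and
gives its exact extent. Inequality \eqref{threshold} is the sharp periodic form of the
inequality $8\pi|J|\leq A$ of \cite{DR}.
\item If the inequality in \eqref{threshold} is strict, then $a>0$. By Proposition
\ref{infinity}, there is then exactly one Killing field $\xi-\Omega_H\eta$ which is
time-like for large $\rho$. Its Komar mass per period, $M=m+2\Omega_HJ$, satisfies
$a=1-4M/L$. The threshold thus corresponds to a mass $\frac14$ per unit length. The
critical solution, with $a=0$, exists as well.
\item If $L\to\infty$ with $m$ and $M$ fixed, \eqref{state} becomes
$(8\pi J/A)^2=(M-m)/(M+m)$. This is the relation satisfied by the Kerr metric.
\item We do not treat degenerate horizons, nor rows with several different horizons in
a period. Global Weyl coordinates are part of Definition \ref{def}.
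\end{enumerate}

\subsection{Outline of the proof}

\paragraph{The behaviour at infinity.} Condition (iii) and Theorem \ref{cv} imply
$|\nabla\Phi|\leq C/\rho$. A periodic function which varies on the scale $\rho$ is
independent of $z$ up to $O(\rho^{-\infty})$. Hence every periodic black hole with
$J\neq0$ is asymptotic to a Lewis solution. Its exponent $a$ is read off from the
conserved matrix $\Lambda=\av\Pi$.

\paragraph{The construction.} We solve \eqref{hm} on $\{\rho<R\}$ with Lewis boundary
values. As the model is an exact solution for $\rho\geq2$, the error is at most
$C\ln R$. We show that, near the axis, all the possible divergence lies in one
dilation factor of $\mathbb H^2$. The conservation of $\Lambda$ then forces this factor
to stay bounded. This argument replaces the small data fixed point of \cite{Hu}.

\paragraph{The area.} We integrate the Lax pair of the equations along the line
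$\rho=0$, with the spectral parameter at a pole. This leads to two infinite products of
$2\times2$ matrices, which we evaluate by means of the hypergeometric equation. We
obtain \eqref{state}, and we find that $\rho_0$ is determined by $(h,J,a)$, which gives
uniqueness.

\medskip
Section \ref{secaxis} deals with the regularity at $\rho=0$. The three steps above are
carried out in Sections \ref{secinf}, \ref{secex} and \ref{secarea}, and they are put
together in Section \ref{secend}.

\section{The axis and the horizons}\label{secaxis}

Here we show how to pass from a harmonic map to a periodic solution. Let $d_n^\pm$ be
the distances to the endpoints of the axis rod $[n+\frac h2,n+1-\frac h2]$. The static
solution of \cite{My,KN} is
$$\ln X_{\rm st}=\sum_{n\in\Z}\left(\ln\frac{d_n^++d_n^--(1-h)}{d_n^++d_n^-+(1-h)}
+\frac{1-h}{1+|n|}\right).$$
This function is even, periodic, and harmonic away from the closed axis rods. For each
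pole, $\ln(X_{\rm st}/s^2)$ is regular. We fix a smooth, odd, non-decreasing function
$\chi(z)$, constant near each closed axis rod, with $\chi(z+1)=\chi(z)+1$. We consider
axisymmetric maps with the symmetries
\begin{equation}\label{sym}
\Phi(\rho,z+1)=\Phi(\rho,z)+(0,w),\qquad (X,Y)(\rho,-z)=(X,-Y)(\rho,z).
\end{equation}

\begin{prp}\label{axis}
Let $w\in\R$ and $R\leq\infty$. Let $\Phi$ be an axisymmetric harmonic map on
$\{0<\rho<R\}$ which satisfies \eqref{sym}, and which is at a bounded distance from
$(X_{\rm st},w\chi)$ for small $\rho$. Then $\Phi$ extends smoothly across the open
horizon rods, and the solutions $\Omega,\gamma$ of \eqref{omega}, \eqref{gamma} can be
chosen so that (i) and (ii) hold on $\{\rho<R\}$, with $8J=w$.
\end{prp}

The proof uses the following lemma. Regularity results of this kind are due to
Weinstein, Li--Tian and Nguyen \cite{We1,LT,Ng}. We give a direct proof, which includes
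the poles, at the end of the section.

\begin{lm}\label{reg}
Under these assumptions, $\Phi$ is smooth across the open horizon rods, and for each
pole we have $X=s^2e^u$ and $Y=\mathrm{const}+s^4v$, with $u$ and $v$ regular.
\end{lm}

\begin{proof}[Proof of Proposition \ref{axis}]
By \eqref{sym}, $\Omega_z$ and $\gamma_z$ are periodic and odd in $z$. Therefore
$\Omega$ and $\gamma$ are periodic. In the coordinates of a pole, \eqref{omega} reads
$$d\Omega=\pm e^{-2u}\big(r(4v+sv_s)\,dr-rsv_r\,ds\big).$$
Thus $\Omega$ is regular, and constant on the horizon rod. By periodicity we can make
it vanish on all the horizon rods, and then $\Omega=r^2\omega$ with $\omega$ regular.

The metric has the form \eqref{pole} with $\beta=\gamma-\ln s+\frac12\ln(r^2+s^2)$. Let
$\zeta=r+is$. Equations \eqref{gamma} can be written
$4\gamma_\zeta\rho_\zeta=\rho\,\Phi_\zeta\cdot\Phi_\zeta$. Together with \eqref{curv},
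this gives
\begin{align*}
\zeta\beta_\zeta&=ru_\zeta+\tfrac i2rs\left(u_\zeta^2+X^{-2}Y_\zeta^2\right),\\
\beta_{rr}+\beta_{ss}&=-\frac{u_s}s-\frac14\left(u_r^2+u_s^2+X^{-2}(Y_r^2+Y_s^2)\right).
\end{align*}
By the first equation, $d\beta$ is bounded near the pole, $d\beta=0$ on $\{r=0\}$, and
$d\beta=du$ on $\{s=0\}$. In particular the normal derivative of $\beta$ vanishes on
both rods. The even extension of $\beta$ is then a weak solution of the second
equation, whose right-hand side is smooth. So $\beta$ is regular, $\beta$ is constant
on the horizon rod, and $\beta-u$ is constant on the axis rod. The last constant is the
limit of $\gamma+\ln(\rho/X)$ on that rod. By periodicity, one choice of the additive
constant in $\gamma$ makes it vanish on all the axis rods.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reg}]
Near an interior point of a horizon rod, $\ln X$ and $Y$ are bounded. A line has zero
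capacity in $\R^3$, so $Y$ is a weak solution of $\mathrm{div}(X^{-2}\nabla Y)=0$ across
the rod. De Giorgi's theorem and Caccioppoli's inequality give
$\int_{B_\ell}|\nabla Y|^2\leq C\ell^{1+2\alpha}$ on small balls, for some $\alpha>0$.
The first equation of \eqref{hm} then shows that $\ln X$ is H\"older continuous, and
Schauder estimates give smoothness.

We now fix a pole, and subtract from $Y$ the value of $w\chi$ on the adjacent axis rod.
We write $r=|y|$ and $s=|y'|$, with $(y,y')\in\R^2\times\R^2$. Since $\rho=rs$ and the
change of variables is conformal, $\Phi$ is a harmonic map on an open subset of
$\R^4\setminus\{s=0\}$. In the rest of the proof, $\Delta$ and $\nabla$ refer to $\R^4$.
The functions $u=\ln(X/s^2)$ and $Y/X$ are locally bounded near $\{s=0\}$. With
$E=|\nabla\Phi|^2$, the equations \eqref{hm} imply
$$\Delta(Y/X)=E\,Y/X,\qquad \Delta X^{3/4}\leq\tfrac9{16}E\,X^{3/4}.$$
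On a small ball centred at $(y_0,0)$, let $F=X^{3/4}+|y-y_0|^2-s^2$. The polynomial
$|y-y_0|^2-s^2$ is harmonic, and $X^{3/4}$ is comparable to $s^{3/2}$. Hence, if the
ball is small enough, $F$ is positive, it has a positive lower bound on the boundary,
and
$$\Delta F-EF\leq E\left(s^2-\tfrac7{16}X^{3/4}\right)\leq0 .$$
For $C$ large, the functions $(\pm Y/X-CF)_+$ are bounded, subharmonic for $s>0$, and
zero on the boundary. So they vanish. Taking $y=y_0$, we get $|Y|\leq Cs^{7/2}$, locally
uniformly in $y_0$.

On balls of radius $s/2$, Proposition \ref{facts} gives $|\partial^k\ln X|\leq Cs^{-k}$.
The linear equation for $Y$ then gives $|\partial^kY|\leq Cs^{7/2-k}$. Thus
$X^{-2}|\nabla Y|^2$ extends as a Lipschitz function. With $v=Y/s^4$, the system becomes
\begin{align*}
\Delta u&=-e^{-2u}\left(s^2(4v+sv_s)^2+s^4|\nabla_yv|^2\right),\\
\Delta_yv+v_{ss}+\frac5sv_s&=2\nabla u\cdot\nabla v+8\frac{u_s}s\,v .
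\end{align*}
Since $u$ is bounded, the first equation holds across $\{s=0\}$, and
$u\in C^{2,\alpha}$. The operator in the second one is the Laplacian of
$\R^2\times\R^6$. As $v=O(s^{-1/2})$ and $\nabla v=O(s^{-3/2})$, the function $v$ is an
$H^1$ weak solution across $\{s=0\}$ in that space.

Recall that the $C^{k,\alpha}$ regularity of a function which is radial in $y'$ does not
depend on the dimension of the variable $y'$, and that $u\in C^{k+2,\alpha}$ implies
$u_s/s\in C^{k,\alpha}$. So if $u\in C^{k+2,\alpha}$, the second equation gives
$v\in C^{k+2,\alpha}$, and the first one gives $u\in C^{k+3,\alpha}$. By induction $u$
and $v$ are smooth.
\end{proof}

\section{The behaviour at infinity}\label{secinf}

In this section we determine the asymptotics of an arbitrary periodic black hole with
$J\neq0$. No reflection symmetry is assumed.

\subsection{Conserved and monotone quantities}

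\begin{lm}\label{bdry}
For a periodic solution, $\Theta$ is smooth in the coordinates $(r,s)$ of each pole,
and
\begin{equation}\label{thetapole}
\Theta=\diag(s\,dr,\;r\,ds)+O\big((r+s)^3\big).
\end{equation}
The matrices $\Pi$ and $V$ are bounded for $\rho\leq1$. On the open horizon rods $\Pi$
is a projection onto $\R\xi$, and on the open axis rods it is a projection onto
$\R\eta$. The integrals of $\Pi$ over a horizon rod and over an axis rod have the form
$$Q_H=\begin{pmatrix}h&p\\0&0\end{pmatrix},\qquad
Q_A=\begin{pmatrix}0&0\\q&1-h\end{pmatrix},\qquad p=-4J,$$
and for all $\rho>0$ we have $\av\Pi=\Lambda:=Q_H+Q_A$.
\end{lm}

\begin{proof}
By \eqref{pole}, $G=\diag(r^2,s^2)\,\widehat G$, where
$$\widehat G=\begin{pmatrix}-e^{-u}+r^2s^2\omega^2e^u&-s^2\omega e^u\\
-r^2\omega e^u&e^u\end{pmatrix},\qquad\det\widehat G=-1 .$$
Therefore
$\Theta=\widehat G^{-1}\diag(s\,dr,r\,ds)\,\widehat G+\frac12rs\,\widehat G^{-1}d\widehat G$,
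which gives \eqref{thetapole}. The forms $d\rho$ and $dz$ are orthogonal, of length
$\sqrt{r^2+s^2}$, so $\Pi$ and $V$ are bounded. On $\{r=0\}$ we find
$\Pi=\widehat G^{-1}\diag(1,0)\,\widehat G$ with $\widehat G$ upper triangular. This is a
projection onto $\R\xi$. The case $s=0$ is symmetric. Since $*\Theta$ is closed and
periodic, $\av\Pi$ is constant, and we compute it by letting $\rho\to0$. The value of
$p$ comes from \eqref{entries}.
\end{proof}

We introduce
$$P(\rho)=\av{\rho\,\partial_\rho\ln X}-1,\qquad
I(\rho)=\rho^2\av{|\Phi_\rho|^2-|\Phi_z|^2}=4\rho\av{\gamma_\rho}.$$
The function $\rho\,\partial_\rho\ln X$ is bounded near $\rho=0$. It tends to $2$ on the
open axis rods and to $0$ on the open horizon rods. Hence \eqref{hm} gives
\begin{equation}\label{flux}
P(\rho)=1-2h-\int_0^\rho\av{X^{-2}|\nabla Y|^2}\rho'\,d\rho' .
\end{equation}
Averaging \eqref{curv}, we also obtain
\begin{equation}\label{mono}
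(I/\rho)'=-\av{|\nabla\Phi|^2},\qquad I'=-2\rho\av{|\Phi_z|^2}.
\end{equation}
In particular $P$ and $I$ are non-increasing.

\subsection{Convergence to a Lewis solution}

\begin{prp}\label{infinity}
A periodic solution with $J\neq0$ is a periodic black hole if and only if $I$ is
bounded on $[1,\infty)$. In that case the following holds.
\begin{enumerate}
\item The eigenvalues of $\Lambda$ are $\lambda_\pm=\frac{1\pm a}2$, with
$0\leq a<1-2h$, and $P(\rho)\to a$ as $\rho\to\infty$. We call $a$ the \emph{exponent}
of the solution.
\item We have $\Theta=\Lambda\,d\rho+O(\rho^{-\infty})$ and
$G=G_\infty\rho^{2\Lambda}+O(\rho^{-\infty})$, where $G_\infty$ and $G_\infty\Lambda$ are
constant symmetric matrices and $\det G_\infty=-1$.
\item $X$ is given by \eqref{lewis} up to $O(\rho^{-\infty})$, and $Y-8Jz$ is bounded.
\item The level sets of $t$ are metrically complete at infinity.
\end{enumerate}
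\end{prp}

We start with an estimate which will also serve on bounded domains.

\begin{lm}\label{far}
Let $4\leq R_1\leq\infty$, and let $(\Phi,\Omega)$ solve \eqref{omega}, \eqref{hm} on
$\{1\leq\rho\leq R_1\}$, with $X$ and $\Omega$ periodic. Assume that $|I|\leq K$, and
that $|\ln X|+|\Omega|\leq K$ at $(\rho,z)=(2,0)$. Let $\Lambda=\av\Pi$. Then
$|\Lambda|\leq C(K)$ and
\begin{align*}
|\nabla\Phi|&\leq C(K)\,\rho^{-1}&&\text{for }\tfrac32\leq\rho\leq\tfrac34R_1,\\
|\Pi-\Lambda|+|V|+|G_z|&\leq C(k,K)\,\rho^{-k}&&\text{for }2\leq\rho\leq\tfrac12R_1
\text{ and all }k .
\end{align*}
\end{lm}

\begin{proof}
By \eqref{mono}, the integral of $\av{|\nabla\Phi|^2}$ over
$[\frac23\rho,\frac43\rho]$ is at most $CK/\rho$. So the integral of $|\nabla\Phi|^2$
over a ball of $\R^3$ of radius $\rho/3$, centred at distance $\rho$ from the axis, is
at most $CK\rho$. The mean value inequality gives the first estimate.

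It follows that $X^{\pm1}\leq C\rho^C$. We apply Proposition \ref{facts} on balls of
radius $\rho/4$, and integrate \eqref{omega}. We find that each entry $f$ of $G$,
$G^{-1}$ or $\Pi$ satisfies $|\partial_z^kf|\leq C(k,K)\rho^{C_0-k}$ for all $k\geq0$,
with $C_0$ independent of $k$. Since $f$ has period $1$, both $|f-\av f|$ and $|f_z|$
are bounded by $\sup_z|\partial_z^kf|$ for every $k\geq1$. This gives the second
estimate. The bound on $\Lambda$ is obtained at $\rho=2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{infinity}]
Assume (iii). For $\rho_1\geq1$, the metric $e^{2\gamma}(d\rho^2+dz^2)$ is then complete
on $[\rho_1,\infty)\times\R/\Z$. Its curvature is non-negative by \eqref{curv}, and the
total geodesic curvature of the boundary is $-\av{\gamma_\rho}(\rho_1)$. Theorem
\ref{cv} gives $I(\rho_1)\geq0$. As $I$ is non-increasing, it is bounded.

From now on we only assume that $I$ is bounded. Lemma \ref{far} gives the expansion of
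$\Theta$, and
$$\partial_\rho(G\rho^{-2\Lambda})=2\rho^{-1}G(\Pi-\Lambda)\rho^{-2\Lambda}
=O(\rho^{-\infty}),\qquad \partial_z(G\rho^{-2\Lambda})=O(\rho^{-\infty}).$$
Hence $G=G_\infty\rho^{2\Lambda}+O(\rho^{-\infty})$ with $G_\infty$ constant, and
$\det G_\infty=-1$ because $\tr\Lambda=1$. The antisymmetric part of
$G_\infty\rho^{2\Lambda}$ is a finite combination of powers and logarithms, and it is
$O(\rho^{-\infty})$. So it vanishes, which proves the second item.

Let $Z=2\Lambda-\mathrm{Id}$. Then $Z^2=a^2\,\mathrm{Id}$, where $a^2:=1-4\det\Lambda$ is
a real number, whose sign we do not know yet. We have
$X=\rho f(\ln\rho)+O(\rho^{-\infty})$, where $f(\tau)=G_\infty(\eta,e^{\tau Z}\eta)$
satisfies $f''=a^2f$. Evaluating the first integral at $\tau=0$ gives
$$f'^2-a^2f^2=G_\infty(\eta,Z\eta)^2-G_\infty(\eta,\eta)\,G_\infty(Z\eta,Z\eta)
=\det(\eta,Z\eta)^2=(8J)^2 .$$
If $a^2<0$, then $f$ is a non-zero sinusoid, which contradicts $X>0$. So we may take
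$a\geq0$, and $f=\pm8|J|\sinh(a(\tau-\tau_0))/a$. The sign is $+$ since $X>0$. By
\eqref{entries} we have $Y_\rho=O(\rho^{-\infty})$, and the third item follows.

In particular $\av{\ln(X/\rho)}/\ln\rho\to a$. Since $P$ is monotone, $P\to a$. As $Y$
is not constant, \eqref{flux} gives $a<1-2h$.

Finally $\rho|\Phi_z|\to0$, because $X_z$ and $Y_z$ are bounded and $\rho/X\to0$. Since
$\rho^2\av{|\Phi_\rho|^2}\geq(1+P)^2$ and $I$ is non-increasing, we get
$I\geq(1+a)^2$. The derivative $\gamma_z$ is bounded for $\rho\geq2$, so
$\gamma\geq\frac14(1+a)^2\ln\rho-C$. For large $\rho$ this yields
$$\rho^{-1}e^\gamma\geq c\,\rho^{-3/4},\qquad
X^{-1/2}e^\gamma\geq c\,\rho^{-1/4}(\ln\rho)^{-1/2}.$$
The first bound is (iii), and the second one proves the last item.
\end{proof}

\section{Construction of a solution with a given exponent}\label{secex}

We now show that all the exponents allowed by Proposition \ref{infinity} occur.

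\begin{prp}\label{exist}
Let $0<h<\frac12$, $J\neq0$ and $0\leq a<1-2h$. There is a periodic black hole,
invariant under $z\mapsto-z$, with parameters $h$, $J$ and exponent $a$.
\end{prp}

Changing $\phi$ to $-\phi$ if necessary, we assume $w=8J>0$. In this section the
constants depend on $(h,J,a)$, but not on the large parameter $R$.

\subsection{The problem on a cylinder}

With a cut-off in $\rho$, we build a map $\Phi_0=(X_0,Y_0)$ satisfying \eqref{sym},
equal to $(X_{\rm st},w\chi)$ for $\rho\leq\frac32$, and equal to the Lewis solution
\eqref{lewis} with $\rho_0=1$ for $\rho\geq2$. Its tension field vanishes near the
closed axis rods and for $\rho\geq2$, and it is bounded. Moreover
$|\nabla\Phi_0|\leq C/\rho$ for $\rho\geq2$. Let $b_R(\rho)$ be the bounded solution of
$$-\Delta b_R=\sup|\mathcal T(\Phi_0)|\;\mathbf 1_{\{\rho\leq2\}},\qquad b_R(R)=0 .$$
We have $0\leq b_R\leq C\ln R$, and $b_R=C\ln(R/\rho)$ for $\rho\geq2$.

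\begin{lm}\label{cyl}
There is an axisymmetric harmonic map $\Phi_R=(X_R,Y_R)$ on $\{0<\rho<R\}$ which
satisfies \eqref{sym} and
\begin{equation}\label{barrier}
\dist(\Phi_R,\Phi_0)\leq b_R,\qquad |Y_R-Y_0|\leq C .
\end{equation}
\end{lm}

\begin{proof}
Following \cite{We2}, we exhaust $\{0<\rho<R\}\subset\R^3$ by smooth bounded domains and
solve the Dirichlet problem with boundary values $\Phi_0$. By Proposition \ref{facts}
and the maximum principle, the solutions are at distance at most $b_R$ from $\Phi_0$. A
subsequence converges to a harmonic map $\Phi_R$ with the same bound.

The distance between two harmonic maps with this bound is bounded, subharmonic, and
tends to $0$ as $\rho\to R$. By comparison with the harmonic functions
$\varepsilon(z^2+R^2-\rho^2/2)$, it vanishes. Hence $\Phi_R$ has all the symmetries of
$\Phi_0$, and Lemma \ref{reg} applies to it.

By \eqref{sym}, $Y_R=0$ on $\{z=0\}$ and $Y_R=w/2$ on $\{z=\frac12\}$. In the slab between
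these planes, $Y_R$ equals $w/2$ on the axis rod and $wz$ on $\{\rho=R\}$. The maximum
principle for the second equation of \eqref{hm} gives $0\leq Y_R\leq w/2$ in the slab.
This implies the second bound.
\end{proof}

Let $P_R$ and $I_R$ be the quantities $P$ and $I$ associated to $\Phi_R$. They are
invariant under the dilations of $\mathbb H^2$. Since $b_R\leq C$ for $\rho\geq R/4$,
\eqref{barrier} and Proposition \ref{facts} give
\begin{equation}\label{outer}
|I_R(R/2)|\leq C,\qquad \av{\ln(X_R/\rho)}(R/4)=(a+o(1))\ln R .
\end{equation}

\subsection{A uniform estimate up to a dilation}

\begin{lm}\label{unif}
There are numbers $0<c_R\leq C$ such that
$$\dist\big(c_R\Phi_R,(X_0,c_RY_0)\big)\leq C\ \text{ for }\rho\leq2,\qquad
|I_R|\leq C\ \text{ on }[1,R/2].$$
\end{lm}

\begin{proof}
The function $U=\ln(X_R/\rho^2)$ is periodic and superharmonic for $\rho>0$. By the
minimum principle, $\underline U(\rho)=\min_zU(\rho,z)$ is a concave function of
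$\ln\rho$. It is bounded from below as $\rho\to0$, so it is non-increasing. By
\eqref{barrier}, $|\underline U(1)|+|\underline U(R/2)|\leq C\ln R$. Concavity now gives
$$0\leq\underline U(1)-\underline U(5)\leq
\frac{\ln5}{\ln(R/2)}\big(\underline U(1)-\underline U(R/2)\big)\leq C .$$

We set $c_R=e^{-\underline U(5)}$ and $\psi=U-\underline U(5)+1$. On $\{0<\rho\leq5\}$,
$\psi$ is superharmonic and $\psi\geq1$. Moreover $\psi\leq C$ at some point of
$\{\rho=1\}$. The weak Harnack inequality gives $\int_1^4\av\psi\,d\rho\leq C$. Let
$\vartheta(\rho)$ be a cut-off supported in $(1,4)$ and equal to $1$ on $[2,3]$. Testing
the equation $-\Delta\psi=X_R^{-2}|\nabla Y_R|^2$ against $\vartheta^2$ and against
$\vartheta^2/\psi$, we obtain
$$\int_2^3\av{\psi+|\nabla\ln\psi|^2+X_R^{-2}|\nabla Y_R|^2}d\rho\leq C .$$
We choose $\rho_*\in[2,3]$ where the integrand is at most $C$. On $\{\rho=\rho_*\}$, the
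mean and the oscillation of $\ln\psi$ are bounded, so $C^{-1}\leq c_RX_R\leq C$. Hence
$$c_Rw=\av{c_R\,\partial_zY_R}(\rho_*)\leq
C\av{X_R^{-2}|\nabla Y_R|^2}^{1/2}(\rho_*)\leq C,$$
which bounds $c_R$.

The tension field of $(X_0,c_RY_0)$ is therefore uniformly bounded on $\{\rho\leq3\}$.
The distance from this map to the harmonic map $c_R\Phi_R$ is periodic, and bounded for
each $R$. By \eqref{barrier} it is at most $C$ on $\{\rho=\rho_*\}$. The maximum
principle gives the first estimate of the lemma. Proposition \ref{facts} then gives
$|I_R(1)|\leq C$, and we conclude with \eqref{outer} and the monotonicity of $I_R$.
\end{proof}

\subsection{Proof of Proposition \ref{exist}}

We apply Lemma \ref{far} to $c_R\Phi_R$, with $R_1=R/2$, and we denote by $\Lambda_R$ the
conserved matrix. For this we normalize $\Omega$ by $\Omega(2,0)=0$. Adding a constant
to $\Omega$ conjugates $\Pi$ by a constant matrix, so it does not affect
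$\det\Lambda_R$.

By Lemmas \ref{far} and \ref{unif} and Proposition \ref{facts}, along a sequence
$R\to\infty$ we have $c_R\to c\geq0$ and $c_R\Phi_R\to\Phi$ in
$C^\infty_{\rm loc}(\{\rho>0\})$. The limit satisfies the assumptions of Proposition
\ref{axis}, with $cw$ in place of $w$. So it defines a periodic solution, for which $I$
is bounded on $[1,\infty)$. If $c>0$, this is a periodic black hole by Proposition
\ref{infinity}, and we call $a'$ its exponent. If $c=0$, then $Y=0$ by \eqref{barrier},
and we set $a'=1-2h$. In both cases, using \eqref{flux} and Lemma \ref{bdry} when
$c=0$, we have
$$\lim_{\rho\to\infty}P(\rho)=a',\qquad
\lim_{R\to\infty}(1-4\det\Lambda_R)=1-4\det\Lambda=a'^2 .$$

We must show that $c>0$ and $a'=a$. By \eqref{outer} and Lemma \ref{unif},
\begin{equation}\label{mean}
\bar P_R:=\frac1{\ln R}\int_1^{R/4}P_R\,\frac{d\rho}\rho=a+\frac{\ln c_R}{\ln R}+o(1).
\end{equation}
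The functions $P_R$ are non-increasing and converge to $P$ locally uniformly. Hence
\begin{equation}\label{sup}
\limsup\bar P_R\leq a' .
\end{equation}
Assume that $a'>0$, and let $0<a''<a'$. By \eqref{entries} and Lemma \ref{far}, there is
$\rho_1$ such that, for $R$ large and $\rho_1\leq\rho\leq R/4$,
$$(\rho\,\partial_\rho\ln X_R-1)^2\geq1-4\det\Lambda_R-C/\rho\geq a''^2 .$$
So $\rho\,\partial_\rho\ln X_R-1$ keeps the same sign on this connected set. The sign is
positive, since $P_R(\rho_1)\to P(\rho_1)\geq a'$. Thus $P_R\geq a''$ on
$[\rho_1,R/4]$, and we obtain
\begin{equation}\label{inf}
\liminf\bar P_R\geq a'\qquad\text{if }a'>0 .
\end{equation}

If $c=0$, then \eqref{mean} and \eqref{inf} give $a\geq a'=1-2h$, contrary to our
assumption. So $c>0$ and $\bar P_R\to a$. Now \eqref{sup} gives $0\leq a\leq a'$, and
\eqref{inf} gives $a\geq a'$ when $a'>0$. Therefore $a'=a$. The map $c^{-1}\Phi$ has the
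same functions $P$ and $I$ as $\Phi$, and it satisfies \eqref{sym} with $w=8J$. By
Propositions \ref{axis} and \ref{infinity}, it defines the required periodic black
hole. \qed

\section{The area of the horizons}\label{secarea}

It remains to relate the exponent to the geometry of the horizon. We use the linear
system of Belinski--Zakharov and Maison \cite{BZ,Ma}. The idea of integrating it along
the rods is due to Varzugin \cite{Va} and to Neugebauer and Meinel \cite{NM}, in the
case of finitely many rods; see also \cite{LuT}.

\begin{prp}\label{area}
A periodic black hole with $J\neq0$ and exponent $a$ satisfies \eqref{state}. Moreover,
its matrix $G_\infty$ is determined by $(h,J,a)$.
\end{prp}

We translate $z$ so that the axis rods are $[n,n+1-h]$ and the horizon rods are
$[n-h,n]$. We set $\delta_\pm=\lambda_\pm-h\in(0,1)$. The relation
$\det\Lambda=\lambda_+\lambda_-$ reads
\begin{equation}\label{pq}
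pq=-\delta_+\delta_- .
\end{equation}
Thus $Q_H$, $Q_A$ and $\Lambda$ depend only on $(h,J,a)$. The same is true of the
vectors $x_n=n^\Lambda\xi_n$ and $y_n=n^\Lambda\eta_n$, where $\xi_0=\xi$, $\eta_0=\eta$
and
\begin{equation}\label{rec}
\begin{split}
\xi_n&=\Big(\mathrm{Id}-\frac{Q_H}n\Big)\Big(\mathrm{Id}-\frac{Q_A}{n-h}\Big)\xi_{n-1},\\
\eta_n&=\Big(\mathrm{Id}-\frac{Q_A}n\Big)\Big(\mathrm{Id}-\frac{Q_H}{n-1+h}\Big)\eta_{n-1}.
\end{split}
\end{equation}
Since $(2\Lambda-\mathrm{Id})^2=a^2\,\mathrm{Id}$, we have, with a constant which stays
bounded as $a\to0$,
\begin{equation}\label{cond}
|n^\Lambda|\,|n^{-\Lambda}|\leq Cn^a(1+\ln n)^2 .
\end{equation}

\begin{lm}\label{prod}
The sequences $x_n$ and $y_n$ converge to vectors $x$ and $y$ such that
$$\det(x,\Lambda x)=-\frac Kp\,\frac{\Gamma(1-h)^2}{\Gamma(\delta_+)\Gamma(\delta_-)},\qquad
\det(y,\Lambda y)=\frac Kq\,\frac{\Gamma(h)^2}{\Gamma(-\delta_+)\Gamma(-\delta_-)},$$
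where $K=\Gamma(1+a)\Gamma(1-a)\,\Gamma(\lambda_+)^{-2}\,\Gamma(\lambda_-)^{-2}$.
\end{lm}

\begin{lm}\label{match}
The symmetric bilinear form $\mathcal G=G_\infty4^\Lambda$ satisfies
$$\mathcal G(x,e)=-2\kappa\det(e,y)\qquad\text{for all }e\in\R^2 .$$
\end{lm}

These lemmas are proved in Sections \ref{secprod} and \ref{secmatch}. We first deduce
the proposition from them.

\begin{proof}[Proof of Proposition \ref{area}]
Define a matrix $S$ by $\mathcal G(e,e')=\det(e,Se')$. Then $\det S=\det\mathcal G=-4$.
The matrix $\Lambda$ is self-adjoint for $\mathcal G$ and has trace $1$, so
$S\Lambda=(\mathrm{Id}-\Lambda)S$. Lemma \ref{match} says that $Sx=-2\kappa y$. Hence
$$4\kappa^2\det(y,\Lambda y)=\det(Sx,\Lambda Sx)
=\det\big(Sx,S(\mathrm{Id}-\Lambda)x\big)=4\det(x,\Lambda x).$$
With Lemma \ref{prod} and \eqref{pq}, this gives
$$p^2\kappa^2=\frac{\Gamma(1-h)^2}{\Gamma(h)^2}\,
\frac{\Gamma(1-\delta_+)\,\Gamma(1-\delta_-)}{\Gamma(\delta_+)\,\Gamma(\delta_-)} .$$
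By \eqref{AJ} we have $8\pi|J|/A=|p|\kappa/h$. Since $1-\delta_\pm=\lambda_\mp+h$, we
obtain \eqref{state}.

In particular $\kappa$ is determined by $(h,J,a)$. So are $Sx=-2\kappa y$ and
$S\Lambda x=(\mathrm{Id}-\Lambda)Sx$. By Lemma \ref{prod}, $(x,\Lambda x)$ is a basis.
Therefore $S$, and with it $G_\infty$, is determined by $(h,J,a)$.
\end{proof}

\subsection{Proof of Lemma \ref{prod}}\label{secprod}

For $n\geq2$, the matrix which maps $\xi_{n-1}$ to $\xi_n$ is
$\mathrm{Id}-\Lambda/n+O(n^{-2})=n^{-\Lambda}(n-1)^\Lambda+O(n^{-2})$. Thus
\begin{equation}\label{incr}
x_n-x_{n-1}=n^\Lambda\,O(n^{-2})\,(n-1)^{-\Lambda}x_{n-1}.
\end{equation}
Since $a<1$, \eqref{cond} shows that $x_n$ converges. For fixed $h$ and $p$, the
convergence is uniform for $a$ close to $0$, so $x$ is continuous at $a=0$. The same
holds for $y$. We may therefore assume $a>0$.

The vectors $e_\pm=(1,\delta_\pm/p)$ are eigenvectors of $\Lambda$ for $\lambda_\pm$. We
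write $x=k_+e_++k_-e_-$, so that
\begin{equation}\label{detx}
\det(x,\Lambda x)=a^2k_+k_-/p .
\end{equation}
By \eqref{incr}, the components of $x_n-x$ along $e_-$ and $e_+$ are $O(n^{-1})$ and
$O(n^{a-1})$. If we write $\xi_n=(f_n,g_n)$, it follows that
$$f_n=k_-n^{-\lambda_-}+k_+n^{-\lambda_+}+O(n^{-1-\lambda_-}).$$
Let $f(\tau)=\sum f_n\tau^n$ and $g(\tau)=\sum g_n\tau^n$. Since $0<\lambda_\pm<1$ and
$\lambda_++\lambda_-=1$, we get, as $\tau\to1^-$,
\begin{equation}\label{abel}
f(\tau)=k_-\Gamma(\lambda_+)(1-\tau)^{-\lambda_+}
+k_+\Gamma(\lambda_-)(1-\tau)^{-\lambda_-}+O(1).
\end{equation}

We now compute $f$. The recursion \eqref{rec} reads $f_0=1$, $g_0=0$ and
$$(n-h)g_n=(n-1)g_{n-1}-qf_{n-1},\qquad nf_n=(n-h)f_{n-1}-pg_n .$$
Equivalently,
$$\tau(1-\tau)g'=hg-q\tau f,\qquad \tau(1-\tau)f'=(1-h)\tau f-pg .$$
We eliminate $g$ and use $pq=h(1-h)-\lambda_+\lambda_-$. This gives
$$\tau(1-\tau)^2f''+(1-\tau)\big(1-h-(3-h)\tau\big)f'
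+\big(\lambda_+\lambda_--(1-h)(1-\tau)\big)f=0 .$$
This equation has three regular singular points. Its exponents are $\{0,h\}$ at $0$,
$\{-\lambda_+,-\lambda_-\}$ at $1$, and $\{1,1-h\}$ at $\infty$. Consequently
$$f(\tau)=(1-\tau)^{-\lambda_+}\,{}_2F_1(\lambda_-,\delta_-;1-h;\tau).$$
We have $1-h-\lambda_--\delta_-=a\in(0,1)$. Gauss's connection formula at $\tau=1$ yields
$$f(\tau)=\sum_\pm\frac{\Gamma(1-h)\,\Gamma(\pm a)}{\Gamma(\lambda_\pm)\,\Gamma(\delta_\pm)}\,
(1-\tau)^{-\lambda_\pm}+O(1).$$
We compare with \eqref{abel} to find $k_\pm$, and insert the result in \eqref{detx}.
Since $a^2\Gamma(a)\Gamma(-a)=-\Gamma(1+a)\Gamma(1-a)$, we obtain the first formula of
the lemma.

The second one follows by exchanging $\xi$ and $\eta$. This exchanges $h$ with $1-h$ and
$p$ with $q$, replaces $\delta_\pm$ by $-\delta_\mp$, and changes the sign of the
determinant. \qed

\subsection{Proof of Lemma \ref{match}}\label{secmatch}

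Let $D=\sqrt{\rho^2+z^2}$ and $\mu_\pm=\frac12(D\pm z)$. In the coordinates of the pole
$z=0$, we have $D=\frac12(r^2+s^2)$, $\mu_+=\frac12r^2$ and $\mu_-=\frac12s^2$. We define
$$\mathcal A=\frac\Theta\rho=\frac12G^{-1}dG,\qquad
\mathcal D=\frac{*\Theta-z\mathcal A}D,\qquad
B_\pm=\mathcal A\pm\mathcal D=\frac{\rho\,\Theta}{D(D\pm z)}\pm\frac{*\Theta}D .$$
We have $d\mathcal A=-2\mathcal A\wedge\mathcal A$, and a pointwise computation gives
$$\mathcal D\wedge\mathcal D=\mathcal A\wedge\mathcal A,\qquad
\mathcal A\wedge\mathcal D+\mathcal D\wedge\mathcal A=\frac zD\,d\mathcal A .$$
Since $d{*\Theta}=0$ and $d(z/D)=-\rho\,{*d}(1/D)$, we also have
$d\mathcal D=-\frac zD\,d\mathcal A$. Therefore $dB_\pm+B_\pm\wedge B_\pm=0$. Note that
when $\Theta$ is replaced by $\Lambda\,d\rho$, the form $B_\pm$ becomes
$\Lambda\,d\ln\mu_\pm$.

Let $n$ be a large integer. On the half-plane $\{\rho>0\}$ we solve
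$$dF_\pm=F_\pm B_\pm,\qquad F_\pm=(n/2)^\Lambda\ \text{ at }(\rho,z)=(n,0).$$
Since $\tr B_\pm=d\ln\mu_\pm$, we have $\det F_\pm=\mu_\pm$. The forms $G\mathcal A$ and
$G\mathcal D$ take values in symmetric matrices, so $B_+^TG+GB_-=dG$. Hence the matrix
$\mathcal G_n=(F_+^T)^{-1}GF_-^{-1}$ is constant. Evaluating it at $(n,0)$ and using
Proposition \ref{infinity}, we find
\begin{equation}\label{Gn}
\mathcal G_n\to G_\infty4^\Lambda=\mathcal G\qquad\text{as }n\to\infty .
\end{equation}
We will evaluate $\mathcal G_n$ a second time, at the pole. To get there, we follow
$F_+$ down the half-line $\{\rho=0,\,z>0\}$, and $F_-$ up the half-line
$\{\rho=0,\,z<0\}$.

\paragraph{From infinity to the rods.} By Lemma \ref{bdry}, $B_+$ is smooth up to
$\{\rho=0,\,z>0\}$ in the coordinates of the poles. So $F_+$ extends continuously to
this half-line. By Lemma \ref{bdry} and Proposition \ref{infinity},
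$$|B_+-\Lambda\,d\ln\mu_+|\leq\frac{C}{D(1+\rho)^2}\qquad\text{for }z\geq0 .$$
Consider the broken line from $(n,0)$ to $(n,n)$ and then to $(0,n)$. Along it we have
$\frac12\leq\mu_+/n\leq2$, and the integral of the above error is $O(1/n)$. The matrix
$n^{-\Lambda}F_+\,(\mu_+/n)^{-\Lambda}$ is the identity at the starting point.
Gronwall's lemma, and the same argument in $\{z\leq0\}$, give
\begin{equation}\label{top}
F_\pm(0,\pm n)=n^\Lambda\big(\mathrm{Id}+O(1/n)\big).
\end{equation}

\paragraph{Along the rods.} On $\{\rho=0,\,z>0\}$ the equation is
$\partial_zF_+=F_+\Pi/z$. On a rod $[z_1,z_2]$, $\Pi$ is a projection onto a fixed
line, and the restriction of $F_+/z$ to this line is constant. Thus
$\partial_zF_+=F_+(0,z_2)\,\Pi/z_2$, and
$$F_+(0,z_1)=F_+(0,z_2)\Big(\mathrm{Id}-\frac Q{z_2}\Big),$$
where $Q$ is $Q_H$ or $Q_A$ according to the type of the rod. For $z_1=0$ this holds as
a limit. The same formula holds for $F_-$ on $\{z<0\}$, with $|z|$ in place of $z$. So
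the limits $F_+(0,0^+)$ and $F_-(0,0^-)$ exist, and by \eqref{rec}
$$\tilde x_n:=F_+(0,0^+)\xi=F_+(0,n)\,\xi_n,\qquad
\tilde y_n:=F_-(0,0^-)\eta=F_-(0,-n)\,\eta_n .$$
Since $a<1$, \eqref{top} and \eqref{cond} imply that $\tilde x_n\to x$ and
$\tilde y_n\to y$.

\paragraph{Around the pole.} Here $n$ is fixed. We have $*dr=-ds$ and $*ds=dr$, so
\eqref{thetapole} gives
\begin{align*}
B_+&=\diag\big(d\ln(r^2/D),\;d\ln D\big)+O(r+s)&&\text{for }s\leq r,\\
B_-&=\diag\big(d\ln D,\;d\ln(s^2/D)\big)+O(r+s)&&\text{for }r\leq s .
\end{align*}
We integrate along the arcs $D=\mathrm{const}$, from the rods to the diagonal
$\{r=s\}$. As we approach the pole along the diagonal, we obtain
$$F_+\to F_+(0,0^+)\diag(\tfrac12,1),\qquad F_-\to F_-(0,0^-)\diag(1,\tfrac12).$$
By the definition of $\mathcal G_n$ and Cramer's rule,
$$\mathcal G_n(F_+\xi,e)=G(\xi,F_-^{-1}e)
=\frac{G(\xi,\xi)}{\mu_-}\det(e,F_-\eta)+\frac{G(\xi,\eta)}{\mu_-}\det(F_-\xi,e).$$
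Along the diagonal, \eqref{pole} and \eqref{AJ} give $G(\xi,\xi)/\mu_-\to-2\kappa$ and
$G(\xi,\eta)/\mu_-\to0$. Therefore
$$\mathcal G_n(\tilde x_n,e)=-2\kappa\det(e,\tilde y_n).$$
We let $n\to\infty$ and use \eqref{Gn}. This proves Lemma \ref{match}. \qed

\section{Proof of Theorem \ref{main}}\label{secend}

For $h<\frac12$, let $\mathcal F(a)$ be the right-hand side of \eqref{state}, and let
$\Psi=\Gamma'/\Gamma$. Since $\Psi$ is strictly concave on $(0,\infty)$, we have for
$0<a<1-2h$
$$2(\ln\mathcal F)'(a)=\big(\Psi(\lambda_++h)-\Psi(\lambda_+-h)\big)
-\big(\Psi(\lambda_-+h)-\Psi(\lambda_--h)\big)<0 .$$
Moreover $\mathcal F(0)=j_*(h)^2$, and $\mathcal F(a)\to0$ as $a\to1-2h$. So
$\mathcal F$ is a bijection from $[0,1-2h)$ onto $(0,j_*(h)^2]$.

Consider a periodic black hole with parameters $(h,A,J)$, where $J\neq0$. By Proposition
\ref{infinity}, it has an exponent $a\in[0,1-2h)$, so that $h<\frac12$, and it has the
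asymptotic properties stated in the theorem. By Proposition \ref{area},
$(8\pi J/A)^2=\mathcal F(a)$. This proves \eqref{state} and the necessity of
\eqref{threshold}.

Conversely, assume \eqref{threshold}, and let $a$ be the solution of \eqref{state}.
Proposition \ref{exist} provides a periodic black hole, invariant under $z\mapsto-z$,
with parameters $h$, $J$ and exponent $a$. By Proposition \ref{area}, its horizons have
area $A$.

Finally, consider two periodic black holes with the same parameters $(h,A,J)$, and let
$\Phi_1,\Phi_2$ be the associated harmonic maps. They have the same exponent, since
$\mathcal F$ is injective. They have the same matrix $\Lambda$ by \eqref{pq}, and the
same matrix $G_\infty$ by Proposition \ref{area}. As their angular momenta agree, we can
choose the twist potentials so that $Y_1=Y_2$ on all the axis rods. The function
$\dist(\Phi_1,\Phi_2)$ is then periodic, subharmonic, and bounded near $\rho=0$ by (ii).
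By Proposition \ref{infinity}, as $\rho\to\infty$ we have $X_1/X_2\to1$ and
$X_1\to\infty$, while $Y_1-Y_2$ stays bounded. So $\dist(\Phi_1,\Phi_2)$ tends to $0$ at
infinity, and the maximum principle gives $\Phi_1=\Phi_2$. The functions $\Omega$ and
$\gamma$ are determined by \eqref{omega}, \eqref{gamma} and (ii). Hence the two metrics
coincide, and Theorem \ref{main} is proved. \qed

\end{document}
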